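\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notations}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\P{\mathbb{P}}
\def\bif{\mathrm{bif}}
\def\supp{\operatorname{supp}}
\def\un{{\underline n}}
\def\dif{\mathrm{d}}

\title{Bifurcation currents of rational maps: Curvature and laminarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a holomorphic family of rational maps of degree $d\ge2$ over a complex manifold of dimension $m$, with bifurcation current $T_\bif$. We prove that, for every $1\le p<m$, the current $T_\bif^p$ is laminar outside the support of $T_\bif^{p+1}$. In addition:
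\begin{itemize}
\item the family is stable along each plaque, and every stable deformation of a point of a plaque takes place inside that plaque;
\item in two-parameter families, such as cubic polynomials or quadratic rational maps, $T_\bif$ is laminar on the whole complement of the support of the bifurcation measure;
\item the bifurcation measure governs the asymptotic curvature of the curves obtained by prescribing the $n$-th images of $m-1$ critical points.
\end{itemize}
The main tool is an exponentially precise approximation of the Lyapunov exponent by truncated Jacobians of critical orbits with respect to the parameter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(f_\lambda)_{\lambda\in\Lambda}$ be a holomorphic family of rational maps of degree $d\geq2$, parametrized by a complex manifold of dimension $m$. Following Lyubich \cite{Ly} and Ma\~n\'e--Sad--Sullivan \cite{MSS}, the family is called \emph{stable} if its Julia sets locally move by a holomorphic motion conjugating the dynamics. Let $\mu_\lambda$ be the measure of maximal entropy of $f_\lambda$ and $L(\lambda)$ its Lyapunov exponent. The function $L$ is continuous and psh, and DeMarco \cite{DeM} showed that the \emph{bifurcation current}
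\[T_\bif:=dd^cL\]
vanishes exactly where the family is stable. The powers $T_\bif^p$ were introduced by Bassanelli and Berteloot \cite{BB07}. Their supports filter the parameter space, down to the support of the \emph{bifurcation measure} $\mu_\bif:=T_\bif^m$.

On $\supp(T_\bif^p)\setminus\supp(T_\bif^{p+1})$, one expects $p$ directions of bifurcation and $m-p$ directions of stable deformation. The precise form of this expectation is the laminarity problem: is $T_\bif^p$ an average of non-crossing complex submanifolds of codimension $p$, away from the support of $T_\bif^{p+1}$? We refer to Dujardin's survey \cite{Du14} for a discussion of the laminarity of bifurcation currents.

The answers known to us concern $p=1$ and $m=2$. Bassanelli and Berteloot \cite{BB09} treated the quadratic rational maps which have an attracting fixed point. Dujardin \cite{Du09} treated a large region of the space of cubic polynomials, in which one critical point is passive, and he proved a non-laminarity statement relative to $\mu_\bif$. These results do not apply near a parameter at which all critical points are active. Such parameters exist outside $\supp(\mu_\bif)$ already for cubic polynomials, by an example of Douady reported in \cite{DF}. Nor can the answer be formal, since the analogous statement fails for Green currents of endomorphisms of $\P^2$ \cite{Du16}.

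In this article we answer the question affirmatively, for every family and every $p$.

\begin{notation}
We normalize $dd^c$ by $dd^c\log|z|=\delta_0$. We write $\omega$ for the Fubini--Study form of mass $1$ on $\P^1$, $[\cdot,\cdot]$ for the chordal distance, $f^\#$ for the chordal derivative, and $\beta$ for the Euclidean K\"ahler form of $\C^m$. We fix $1\le p<m$ and put $q:=m-p$.

A \emph{marked point} is a holomorphic map $a:\Lambda\to\P^1$. Its bifurcation current is
\[T_a:=\lim_{n\to\infty} d^{-n}v_n^*\omega,\qquad v_n(\lambda):=f_\lambda^n(a(\lambda)).\]
Given marked points $a_1,\dots,a_p$ with orbits $(v_n^1),\dots,(v_n^p)$, we set
\[V_n:=(v^1_n,\dots,v^p_n):\Lambda\to(\P^1)^p,\qquad S:=T_{a_1}\wedge\dots\wedge T_{a_p}.\]
When $\Lambda$ is open in $\C^m$, we also set
\[J_n:=\det\left(\mathrm{Id}+\dif V_n\,(\dif V_n)^*\right)^{1/2},\]
computed in the Euclidean and chordal metrics.
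\end{notation}

\subsection*{Statement of the main results}

Plaques and laminar currents are defined in \S\ref{sec:laminar}.

\begin{Theorem}\label{A}
For any holomorphic family of rational maps of degree $d\ge2$ and any $1\le p<m$, the current $T_\bif^p$ is laminar on $\Lambda\setminus\supp(T_\bif^{p+1})$. More precisely, on this open set
\[T_\bif^p=\int[\Delta]\,\dif\nu(\Delta),\]
where each $\Delta$ is a plaque of dimension $m-p$ with the following properties:
\begin{enumerate}
\item the family $(f_\lambda)_{\lambda\in\Delta}$ is stable;
\item if $\varphi:\D\to\Lambda$ is holomorphic, $\varphi(0)\in\Delta$ and $(f_{\varphi(\zeta)})_{\zeta\in\D}$ is stable, then $\varphi(\zeta)\in\Delta$ for all small $\zeta$.
\end{enumerate}
\end{Theorem}

Thus, at a typical parameter for $T_\bif^p$ outside $\supp(T_\bif^{p+1})$, the stable deformations form a germ of manifold of dimension exactly $m-p$. The following special case completes the results of \cite{BB09,Du09}.

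\begin{Corollary}\label{B}
In any two-parameter family of rational maps, $T_\bif$ is laminar outside $\supp(\mu_\bif)$. Almost every parameter outside $\supp(\mu_\bif)$, for the trace measure of $T_\bif$, lies on a unique germ of curve along which the family is stable.
\end{Corollary}

Our method comes from Gauthier, Okuyama and Vigny \cite[Theorem 3.1]{GOV}. They approximate $L$ by truncated logarithms of multipliers, with an error that is exponentially small and locally uniform in the parameter. Integration by parts carries this precision over to the currents $T_\bif^p$, and lets them count hyperbolic components. We replace the multipliers by the derivatives of orbits with respect to the parameter. The truncation is now provided by the term $\mathrm{Id}$ in $J_n$.

\begin{Theorem}\label{C}
Assume that $\Lambda$ is open in $\C^m$, and let $a_1,\dots,a_p$ be marked points. For any compact set $K\subset\Lambda$, there are $C>0$ and $\theta<1$ such that
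\[\left|\left\langle(\log J_{n+1}-\log J_n-pL)\,S,\Omega\right\rangle\right|\le C\theta^n\|\Omega\|_{\mathcal C^2}\]
for all $n\ge0$ and all smooth $(q,q)$-forms $\Omega$ supported in $K$. In particular, $\langle(\log J_n-pnL)\,S,\Omega\rangle$ is bounded by a constant times $\|\Omega\|_{\mathcal C^2}$.
\end{Theorem}

The speed matters here. An error $o(n)$ in the last assertion would not suffice for Theorem~\ref{A}. The reason is that the $dd^c$ of $\log J_n$ measures the curvature of the fibers of $V_n$. The statement is simplest when these fibers are curves.

\begin{Theorem}\label{D}
In the setting of Theorem~\ref{C}, assume $p=m-1$. For a regular value $b$ of $V_n$, let $\kappa\le0$ be the Gaussian curvature of the curve $V_n^{-1}(b)\subset\C^m$. Then, for any test function $\chi$,
\[\frac1{2\pi d^{pn}}\int_{(\P^1)^p}\Big(\int_{V_n^{-1}(b)}\chi\,|\kappa|\,\beta\Big)\,\omega^{\otimes p}(b)=pn\,\langle S\wedge T_\bif,\chi\rangle+O(1).\]
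\end{Theorem}

So the curvature of these curves is $O(d^{pn})$ away from the support of $S\wedge T_\bif$, and of order $nd^{pn}$ near each of its points. This should be compared with the Euler characteristic of the periodic curves of cubic polynomials \cite{BKM}, and with the superlinear growth of the genus found in \cite{Du09} and, for dynatomic curves, in \cite{JX}.

Several other ideas in the proofs have earlier sources. The exponential growth of parametric derivatives at typical parameters is due to De Th\'elin, Gauthier and Vigny \cite{dTGV}, and Lemma~\ref{lm:equi} is close in spirit to the exponential mixing of \cite{dT24}. The principle that bounded genus or curvature yields laminarity goes back to \cite{BLS} and was developed by Dujardin, De Th\'elin \cite{dT04,dT08} and Dinh \cite{Di}. We only control the curvature to first order, so we prove the version we need, using the Poincar\'e metric and a theorem of Sibony and Wong \cite{SW}. The series in Lemma~\ref{lm:expand} is the classical transversality sum, see \cite{Le}. The jet argument in Lemma~\ref{lm:jet} is a parameter space version of \cite[Proposition 3.1]{BJX}.

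Theorems~\ref{C} and~\ref{D} are proved in Section~\ref{sec:approx}. The plaques are constructed in Section~\ref{sec:plaques}, and Section~\ref{sec:cross} shows that they do not cross.

\section{Preliminaries}

\subsection{Laminar currents}\label{sec:laminar}

A \emph{plaque} of dimension $q$ is, in some chart with coordinates $(s,t)\in\C^q\times\C^p$, the graph over an open dyadic cube $Q\subset\C^q$ of a map which is holomorphic near $\overline Q$. Its \emph{subplaques} are its restrictions to the dyadic subcubes of $Q$.

\begin{definition}
A positive closed current of bidimension $(q,q)$ is \emph{laminar} on an open set $W$ if it can be written there as $\int[\Delta]\,\dif\nu(\Delta)$, where $\nu$ is a $\sigma$-finite measure on plaques contained in $W$, taken in countably many charts, and any two of these plaques intersect in a set that is open in both (possibly empty).
\end{definition}

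This is the definition by non-crossing plaques, which originates in \cite{BLS}. The integral does not change if each plaque is replaced by disjoint subplaques covering almost all of it.

\subsection{Green functions and marked points}

We refer to \cite{DeM,DF,DS} for this subsection. Until \S\ref{sec:end}, $U$ is the unit ball of $\C^m$, the family and the marked points $a_1,\dots,a_p$ are holomorphic near $\overline U$, and $K\subset U$ is compact. The constants $C>0$, $M>1$ and $\theta<1$ may depend on these data and change from line to line. For a function $h$ on $U\times\P^1$ and a map $v:U\to\P^1$, we write $h[v](\lambda):=h(\lambda,v(\lambda))$.

Choose holomorphic homogeneous lifts $F_\lambda$ of $f_\lambda$ and lifts $A^i:U\to\C^2\setminus\{0\}$ of $a_i$, and put $A_k^i:=F^k_\lambda(A^i)$. Let $G_\lambda:=\lim d^{-k}\log|F_\lambda^k|$. The function $g(\lambda,[Z]):=G_\lambda(Z)-\log|Z|$ is continuous on $\overline U\times\P^1$, and H\"older continuous in $[Z]$ uniformly in $\lambda$. We have $\mu_\lambda=\omega+dd^cg(\lambda,\cdot)$ and
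\begin{equation}\label{eq:green}
\log|A_k^i|=d^kG_\lambda(A^i)-g[v_k^i].
\end{equation}
Write $T_i:=T_{a_i}=dd^cG_\lambda(A^i)$ and $T_{i,k}:=d^{-k}(v_k^i)^*\omega$. Then
\begin{equation}\label{eq:T}
T_i-T_{i,k}=d^{-k}dd^cg[v_k^i].
\end{equation}
Set $S_k:=T_{1,k}\wedge\dots\wedge T_{p,k}$. Telescoping gives
\begin{equation}\label{eq:S}
S-S_k=d^{-k}\sum_{i=1}^pdd^cg[v^i_k]\wedge R_{i,k},\qquad R_{i,k}:=\bigwedge_{l<i}T_l\wedge\bigwedge_{l>i}T_{l,k}.
\end{equation}
In particular $S_k\to S$. We let $\sigma:=S\wedge\beta^q$ and $\sigma_k:=S_k\wedge\beta^q$ be the trace measures.

The Chern--Levine--Nirenberg inequality (CLN) bounds the mass on $K$ of $dd^cu_1\wedge\dots\wedge dd^cu_l$ by $C\prod\|u_j\|_{L^\infty(U)}$, for continuous psh functions $u_j$. It applies to the $T_i$ and the $T_{i,k}$, whose potentials are uniformly bounded.

We will also use the formula
\begin{equation}\label{eq:sharp}
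(f_\lambda^k)^\#([Z])=d^{-k}\,|\det DF_\lambda^k(Z)|\,\frac{|Z|^2}{|F_\lambda^k(Z)|^2}.
\end{equation}
It shows that $f_\lambda^\#\ge C^{-1}\prod_c[\cdot,c]$, where $c$ runs over the $2d-2$ critical points. Since $g$ is uniformly H\"older, the $\mu_\lambda$-measure of a disk is bounded by a constant times a fixed power of its radius. Hence there is $\alpha\in(0,1)$ such that
\begin{equation}\label{eq:moment}
\int(f_\lambda^\#)^{-\alpha}\,\dif\mu_\lambda\le C\qquad(\lambda\in\overline U).
\end{equation}

\begin{theorem}[\cite{Ly,MSS,DeM}]\label{tm:stable}
Suppose that the critical points $c_1,\dots,c_{2d-2}$ of a holomorphic family are marked. Then $T_\bif=\sum_jT_{c_j}$, and the following are equivalent: the family is stable; $L$ is pluriharmonic; each sequence $\lambda\mapsto f_\lambda^n(c_j(\lambda))$ is normal. Over a simply connected base, the motion of the Julia sets is then global.
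\end{theorem}

\subsection{Truncated Jacobians}

For a holomorphic map $v:U\to\P^1$, let $\nabla v:=\dif v/(1+|v|^2)$, computed in either standard chart. This covector is well defined up to a factor of modulus one. By the chain rule,
\begin{equation}\label{eq:chain}
\nabla v^i_{k+l}=\tau\,\nabla v^i_k+\xi,\qquad|\tau|=(f^l)^\#[v_k^i]\le M^l,\qquad|\xi|\le M^l.
\end{equation}
For $\un=(n_1,\dots,n_p)$ and $I\subset\{1,\dots,p\}$, put $\xi_I:=\bigwedge_{l\in I}\nabla v^l_{n_l}$, with $\xi_\emptyset=1$, and
\[J(\un)^2:=\sum_I|\xi_I|^2,\qquad J^{(i)}(\un)^2:=\sum_{I\not\ni i}|\xi_I|^2.\]
Then $J(n,\dots,n)=J_n$, and $0\le\log J(\un)\le C(1+\max_l n_l)$ by \eqref{eq:chain}. The formula
\[N_i(\xi)^2:=J^{(i)}(\un)^{-2}\sum_{I\not\ni i}|\xi\wedge\xi_I|^2\]
defines a seminorm on covectors. It satisfies $N_i(\xi)\le|\xi|$ and does not depend on $n_i$. Setting $x_i(\un):=N_i(\nabla v^i_{n_i})$, we get
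\begin{equation}\label{eq:split}
J(\un)^2=J^{(i)}(\un)^2\,(1+x_i(\un)^2).
\end{equation}

Up to a dimensional constant, $|\xi_I|^2\beta^m$ equals $\bigwedge_{l\in I}(v^l_{n_l})^*\omega\wedge\beta^{m-|I|}$. So if all $n_l\le k+1$, CLN gives
\begin{equation}\label{eq:volume}
\int_KJ(\un)^2\beta^m\le Cd^{pk},\qquad\int_KJ^{(i)}(\un)^2\beta^m\le Cd^{(p-1)k}.
\end{equation}

If $A$ lifts $v$, then $\nabla v=(A\wedge\dif A)/|A|^2$ up to a factor of modulus one, and $|A|^2=|A\otimes A|$. Therefore each $|\xi_I|\prod_l|A^l_{n_l}|^2$ is the norm of a holomorphic map $H_I$ with values in a fixed Hermitian space, and $H_\emptyset$ does not vanish. With $H:=(H_I)_I$ we have
\begin{equation}\label{eq:H}
\log J(\un)=\log|H|-2\sum_l\log|A^l_{n_l}|.
\end{equation}
If all $n_l\le k+1$, both terms on the right are smooth psh functions bounded by $Cd^k$.

Finally, put $j_n:=|\nabla v^1_n\wedge\dots\wedge\nabla v^p_n|$. For a tuple $\ell=(\ell_1,\dots,\ell_r)$ of orthonormal linear forms on $\C^m$, with $0\le r\le q$, put
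\[\beta_\ell:=\bigwedge_{h=1}^r\frac i2\,\dif\ell_h\wedge\dif\bar\ell_h,\qquad j_n^\ell:=|\nabla v^1_n\wedge\dots\wedge\nabla v^p_n\wedge\dif\ell_1\wedge\dots\wedge\dif\ell_r|.\]
Then $j_n^\ell\le j_n\le J_n$, and for a dimensional constant $c>0$,
\begin{equation}\label{eq:density}
S_n\wedge\beta_\ell\wedge\beta^{q-r}=c\,d^{-pn}(j_n^\ell)^2\beta^m.
\end{equation}

\subsection{An extension lemma}

The following is a form of the theorem of Sibony and Wong \cite{SW}. The unit sphere of $\C^q$ carries its invariant probability measure.

\begin{lemma}\label{lm:SW}
There is $C_0=C_0(m)$ with the following property. Let $\gamma$ be a germ of holomorphic map from $(\C^q,s_0)$ to $\C^p$. Assume that, for $e$ in a subset of measure at least $1/2$ of the unit sphere, $\zeta\mapsto\gamma(s_0+\zeta e)$ extends holomorphically to $|\zeta|<\rho$ with norm at most $1$. Then $\gamma$ extends to $|s-s_0|<\rho/(2C_0)$, where it satisfies $|\gamma(s)-\gamma(s_0)|\le2C_0|s-s_0|/\rho$.
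\end{lemma}

\begin{proof}
Let $P$ be a component of the homogeneous term of degree $l\ge1$ of $\gamma$. By Cauchy's inequality, $|P|\le\rho^{-l}$ on half of the sphere. By the compactness of normalized quasi-psh functions on $\P^{q-1}$, the mean of $\log(|P|/\max|P|)$ on the sphere is at least $-c_ql$. Hence $\max|P|\le(e^{2c_q}/\rho)^l$. It remains to sum the series.
\end{proof}

\section{Approximating the Lyapunov exponent by Jacobians}\label{sec:approx}

By a partition of unity, it is enough to prove Theorems~\ref{C} and~\ref{D} in $U$. We raise the indices of $J(\un)$ one at a time. We show that raising $n_i$ multiplies $J(\un)$ by nearly $f^\#[v^i_{n_i}]$ off a small set, and that $v^i_{n_i}(\lambda)$ is nearly distributed according to $\mu_\lambda$.

\subsection{Transverse expansion}

\begin{lemma}\label{lm:LD}
For all $k\ge0$, $\un\in\{k,k+1\}^p$ and $1\le i\le p$, we have
\[\sigma\big(K\cap\{x_i(\un)\le d^{k/4}\}\big)\le C\theta^k.\]
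\end{lemma}

\begin{proof}
Put $R:=d^{k/4}$ and $\phi:=(1+x_i(\un)^2/R^2)^{-1}$. Let $0\le\chi\le1$ be a test function equal to $1$ on $K$. It suffices to bound $\int\chi\phi\,\dif\sigma$.

Let $H':=(H_I)_{I\not\ni i}$ and $H'':=(H_I)_{I\ni i}$. Then $\phi=|H'|^2/(|H'|^2+|H''/R|^2)$. So $\phi$ is the pull-back of a fixed smooth function on a projective space by the holomorphic map $[H':H''/R]$. Let $\Theta:=dd^c\log|(H',H''/R)|$ be the pull-back of the Fubini--Study form. Both $\pm dd^c\phi$ and $\dif\phi\wedge d^c\phi$ are bounded above by $C\Theta$, whence
\[\pm dd^c(\chi\phi)\le C(\beta+\Theta).\]
The potential of $\Theta$ lies between $\log|H_\emptyset|$ and $\log|H|$, so it is bounded by $Cd^k$. Take $l\ge0$ and $N:=k+1+l$. By \eqref{eq:S}, an integration by parts and CLN,
\[\left|\langle S-S_N,\chi\phi\beta^q\rangle\right|\le Cd^{-N}d^k\le Cd^{-l}.\]

On the other hand, expanding the wedge product with \eqref{eq:chain} gives $j_N\le CM^{pl}J(\un)$. By \eqref{eq:split}, $\phi J(\un)^2\le R^2J^{(i)}(\un)^2$. Then \eqref{eq:density} and \eqref{eq:volume} yield
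\[\langle S_N,\chi\phi\beta^q\rangle\le Cd^{-pN}M^{2pl}R^2d^{(p-1)k}\le CM^{2pl}d^{-k/2}.\]
We conclude by taking $l=\lfloor\varepsilon k\rfloor$, where $M^{2p\varepsilon}=d^{1/4}$.
\end{proof}

\subsection{Distribution of the marked orbits}

For a function $h$ on $U\times\P^1$, set $\bar h(\lambda):=\int h(\lambda,\cdot)\,\dif\mu_\lambda$.

\begin{lemma}\label{lm:equi}
For any smooth function $h$ on $U\times\P^1$, any smooth $(q,q)$-form $\Omega$ supported in $K$, any $k\ge0$ and any $i$,
\[\left|\left\langle(h[v_k^i]-\bar h)\,S,\Omega\right\rangle\right|\le C\theta^k\|h\|_{\mathcal C^2}\|\Omega\|_{\mathcal C^2}.\]
\end{lemma}

\begin{proof}
Expand $\Omega$ in a basis of constant strongly positive forms, and absorb the coefficients in $h$. We may then assume that $\Omega$ is constant and strongly positive, that $h$ is supported in $K\times\P^1$, and that $\|h\|_{\mathcal C^2}\le1$. Write $v:=v_k^i$ and $S=T_i\wedge S'$.

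For $l\ge0$, let $\omega_l$ be $d^{-l}$ times the pull-back of $\omega$ by $(\lambda,z)\mapsto f_\lambda^l(z)$. It is a smooth closed form on $U\times\P^1$ with $\|\omega_l\|_{\mathcal C^2}\le CM^l$. Let $\bar h_l(\lambda)$ be the integral of $h\,\omega_l$ over $\{\lambda\}\times\P^1$. The restriction of $\omega_l$ to this fiber is $\mu_\lambda-d^{-l}dd^c\big(g(\lambda,f_\lambda^l(\cdot))\big)$, so
\begin{equation}\label{eq:hl}
|\bar h_l-\bar h|\le Cd^{-l},\qquad\|\bar h_l\|_{\mathcal C^2}\le CM^l.
\end{equation}

Let $\Gamma$ be the graph of $v$ and $\psi(\lambda,z):=\log[z,v(\lambda)]$. The Poincar\'e--Lelong formula reads
\[[\Gamma]=v^*\omega+\omega+dd^c\psi.\]
Assume for a moment that $S'$ is smooth, and pair this identity with $h\,\omega_l\wedge\Omega\wedge S'$. The left side gives $d^k\langle T_{i,k+l}\wedge S',h[v]\Omega\rangle$. The term $v^*\omega$ gives $d^k\langle T_{i,k}\wedge S',\bar h_l\Omega\rangle$. After an integration by parts, the other two terms are bounded by
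\[CM^l\int_{K\times\P^1}(1+|\psi|)\,\omega\wedge\beta^{q+1}\wedge S'\le CM^l\int_K\beta^{q+1}\wedge S',\]
because $\int|\log[z,w]|\,\omega(z)$ does not depend on $w$. Apply this to the smooth closed positive forms $\bigwedge_{j\ne i}T_{j,N}$ and let $N\to\infty$. We obtain, for the actual $S'$,
\begin{equation}\label{eq:PL}
\left|\langle T_{i,k+l}\wedge S',h[v]\Omega\rangle-\langle T_{i,k}\wedge S',\bar h_l\Omega\rangle\right|\le Cd^{-k}M^l.
\end{equation}

We have $\pm dd^ch[v]\le C(\beta+v^*\omega)$. So by \eqref{eq:T} and CLN, replacing $T_{i,k+l}$ by $T_i$ in the first term of \eqref{eq:PL} costs at most $Cd^{-k-l}d^k$. By \eqref{eq:T} and \eqref{eq:hl}, replacing $T_{i,k}$ by $T_i$ and then $\bar h_l$ by $\bar h$ in the second term costs at most $C(d^{-k}M^l+d^{-l})$. The total error is $C(d^{-l}+d^{-k}M^l)$. We take $l=\lfloor\varepsilon k\rfloor$, where $M^\varepsilon=d^{1/2}$.
\end{proof}

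\subsection{The proof of Theorem~\ref{C}}

Fix a compact neighborhood of $K$ in $U$, and let $\theta_0$ be the rate given by Lemma~\ref{lm:equi} for it. Put $\delta_k:=e^{-\eta k}$, where $\eta>0$ is so small that $e^{8\eta}\theta_0<1$ and $\delta_k\ge d^{-k/8}$. Let $B_k$ be the set of points of $K$ at which, for some $i$,
\[f^\#[v_k^i]\le\delta_k\qquad\text{or}\qquad x_i(\un)\le d^{k/4}\ \text{ for some }\un\in\{k,k+1\}^p.\]

\begin{lemma}\label{lm:step}
We have $\sigma(B_k)\le C\theta^k$. On $K\setminus B_k$, for every $i$ and every $\un\in\{k,k+1\}^p$ with $n_i=k$,
\[\frac{J(\un+e_i)}{J(\un)}=f^\#[v_k^i]\,\big(1+O(d^{-k/8})\big),\qquad\frac{|\nabla v^i_{k+1}|}{|\nabla v^i_k|}=f^\#[v_k^i]\,\big(1+O(d^{-k/8})\big),\]
where $e_i$ is the $i$-th basis vector.
\end{lemma}

\begin{proof}
The function $(f^\#)^2$ is smooth in $(\lambda,z)$. So $h:=\delta_k^2/(\delta_k^2+(f^\#)^2)$ is smooth, with $\|h\|_{\mathcal C^2}\le C\delta_k^{-4}$. It is at least $1/2$ where $f^\#\le\delta_k$, and $\bar h\le C\delta_k^\alpha$ by \eqref{eq:moment}. Lemma~\ref{lm:equi}, with $\Omega$ a cut-off function times $\beta^q$, gives
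\[\sigma\big(K\cap\{f^\#[v_k^i]\le\delta_k\}\big)\le C(\delta_k^\alpha+\delta_k^{-4}\theta_0^k).\]
With Lemma~\ref{lm:LD}, this proves the first assertion.

Next, let $x:=x_i(\un)$ and $y:=x_i(\un+e_i)$. They are defined by the same seminorm, so $y=f^\#[v_k^i]\,x+O(1)$ by \eqref{eq:chain}. By \eqref{eq:split}, the first ratio equals $\sqrt{(1+y^2)/(1+x^2)}$. Outside $B_k$ we have $x\ge d^{k/4}$ and $f^\#[v_k^i]\,x\ge d^{k/8}$, and the first estimate follows. The second is proved in the same way, since $|\nabla v_k^i|\ge x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
We may assume that $k$ is large. Consider the truncated logarithm
\[h:=\tfrac12\log\big((f^\#)^2+\delta_k^4\big).\]
It satisfies $\|h\|_{\mathcal C^2}\le C\delta_k^{-8}$. Since $L=\int\log f^\#\,\dif\mu_\lambda$ and $\log(1+t^2)\le Ct^\alpha$ for $t\ge0$, the bound \eqref{eq:moment} gives $|\bar h-L|\le C\delta_k^{2\alpha}$. By Lemma~\ref{lm:equi} and the choice of $\eta$,
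\[\left|\langle(h[v_k^i]-L)\,S,\Omega\rangle\right|\le C\theta^k\|\Omega\|_{\mathcal C^2}.\]
Let $\un\in\{k,k+1\}^p$ with $n_i=k$. By Lemma~\ref{lm:step}, the function
\[\log J(\un+e_i)-\log J(\un)-h[v_k^i]\]
is $O(d^{-k/8}+\delta_k^2)$ on $K\setminus B_k$. It is $O(k)$ on $B_k$, whose measure is exponentially small. Hence its norm in $L^1(\sigma|_K)$ is exponentially small, and
\[\left|\langle(\log J(\un+e_i)-\log J(\un)-L)\,S,\Omega\rangle\right|\le C\theta^k\|\Omega\|_{\mathcal C^2}.\]
We add these inequalities along the $p$ steps leading from $(k,\dots,k)$ to $(k+1,\dots,k+1)$. The last assertion of the theorem follows by summing over $k$.
\end{proof}

\subsection{Application: the curvature of the fibers}

\begin{proposition}\label{prop:curv}
Let $\chi$ be a test function on $U$. Uniformly in $n$ and in the tuple $\ell$ of $q-1$ orthonormal linear forms,
\[\int\log j_n^\ell\;S_n\wedge\beta_\ell\wedge dd^c\chi=pn\,\langle S\wedge T_\bif\wedge\beta_\ell,\chi\rangle+O(1).\]
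\end{proposition}

\begin{proof}
Put $K:=\supp\chi$ and $\Omega:=\beta_\ell\wedge dd^c\chi$. We first replace $\log j_n^\ell$ by $\log J_n$. Since $t^2\log(1/t)\le1$ on $(0,1]$, the cost is bounded, by \eqref{eq:density} and \eqref{eq:volume}, by
\[Cd^{-pn}\int_K(j_n^\ell)^2\log\frac{J_n}{j_n^\ell}\,\beta^m\le Cd^{-pn}\int_KJ_n^2\,\beta^m\le C.\]
We then replace $S_n$ by $S$. As $\Omega$ is closed, \eqref{eq:S} gives
\[\langle S-S_n,\log J_n\,\Omega\rangle=d^{-n}\sum_i\left\langle g[v_n^i]\,R_{i,n},dd^c\log J_n\wedge\Omega\right\rangle.\]
By \eqref{eq:H}, $\log J_n$ is a difference of psh functions bounded by $Cd^n$. So the right side is bounded, by CLN. Finally, Theorem~\ref{C} gives
\[\langle\log J_n\,S,\Omega\rangle=pn\langle L\,S,\Omega\rangle+O(1),\]
and $\langle L\,S,\Omega\rangle=\langle S\wedge T_\bif\wedge\beta_\ell,\chi\rangle$.
\end{proof}

To interpret this integral, consider the map $\Phi:=(V_n,\ell):U\to(\P^1)^p\times\C^{q-1}$. Give the target the product $\dif y$ of $\omega^{\otimes p}$ and Lebesgue measure. For almost every $y$, the fiber $Y_y:=\Phi^{-1}(y)$ is a smooth closed curve in $U$, possibly empty, and
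\begin{equation}\label{eq:coarea}
\int[Y_y]\,\dif y=d^{pn}\,S_n\wedge\beta_\ell.
\end{equation}
We may assume that no coordinate of $y$ is $\infty$. Define a vector field $X$ along $Y_y$ by
\[\iota_X(\dif\lambda_1\wedge\dots\wedge\dif\lambda_m)=\dif v_n^1\wedge\dots\wedge\dif v_n^p\wedge\dif\ell_1\wedge\dots\wedge\dif\ell_{q-1}.\]
It is holomorphic, tangent to $Y_y$ and nowhere zero, and $|X|/j_n^\ell$ is constant on $Y_y$. By Stokes' formula,
\begin{equation}\label{eq:X}
\int_{Y_y}\chi\,dd^c\log|X|=\int_{Y_y}\log j_n^\ell\;dd^c\chi.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{D}]
Here $q=1$, so $\ell$ is empty and $\Phi=V_n$. On $Y_y$ we have $|\kappa|\,\beta=2\pi\,dd^c\log|X|$. Integrate \eqref{eq:X} with respect to $y$, and use \eqref{eq:coarea} and Proposition~\ref{prop:curv}.
\end{proof}

\section{Construction of the plaques}\label{sec:plaques}

In this section $B$ is the open ball of radius $1/2$ and $K$ is the closed ball of radius $3/4$. We assume that
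\begin{equation}\label{eq:hyp}
S\wedge T_\bif=0\quad\text{on }U,
\end{equation}
and we prove the following.

\begin{proposition}\label{prop:woven}
There is a $\sigma$-finite measure $\nu$ on plaques $\Delta\subset K$ of dimension $q$ such that $S=\int[\Delta]\,\dif\nu(\Delta)$ on $B$, and $L$ is pluriharmonic on $\nu$-almost every $\Delta$.
\end{proposition}

\subsection{Large disks in the fibers}

Let $(s,t)\in\C^q\times\C^p$ be orthonormal linear coordinates. For a unit vector $e\in\C^q$, let $r_{n,e}(\lambda)$ be the supremum of $|(s\circ\varphi)'(0)|$ over all holomorphic maps $\varphi:\D\to U$ such that
\[\varphi(0)=\lambda,\qquad V_n\circ\varphi\text{ is constant},\qquad s\circ\varphi(\D)\subset s(\lambda)+\C e.\]
By Montel's theorem and the maximum principle, it is upper semicontinuous in $(\lambda,e)$. It is positive where $j_n^s>0$.

\begin{lemma}\label{lm:poincare}
Uniformly in $n$, $e$ and the coordinates,
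\[d^{-pn}\int_{B\cap\{j_n^s>0\}}\Big(\frac{j_n^s}{r_{n,e}}\Big)^2\beta^m\le C.\]
\end{lemma}

\begin{proof}
After a unitary change of $s$, we may assume that $e$ is the last basis vector. Put $\ell:=(s_1,\dots,s_{q-1})$ and let $Y=Y_y$ be a regular fiber of $(V_n,\ell)$. Its components are hyperbolic. Let $\varrho$ be the ratio of the Poincar\'e metric of $Y$ to the Euclidean metric, where the Poincar\'e metric of $\D$ is $|\dif\zeta|/(1-|\zeta|^2)$. Thus $1/\varrho(\lambda)$ is the largest value of $|\varphi'(0)|$ for $\varphi:\D\to Y$ with $\varphi(0)=\lambda$. In particular $\varrho\ge1$. Since $|\dif s_q(X)|/|X|=j_n^s/j_n^\ell$, we have on $Y$
\begin{equation}\label{eq:r}
r_{n,e}=\frac{j_n^s}{\varrho\,j_n^\ell}.
\end{equation}

The Poincar\'e length of $X$ is $\varrho|X|$, so the curvature equation reads
\[dd^c\log(\varrho|X|)=\frac2\pi\,\varrho^2\beta\quad\text{on }Y.\]
Let $0\le\chi_0\le1$ be a test function supported in $K$ and equal to $1$ on $B$, and put $\chi:=\chi_0^4$. Then $\pm dd^c\chi\le C\chi_0^2\beta$. By \eqref{eq:X},
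\[\frac2\pi\int_Y\chi\varrho^2\beta=\int_Y\log\varrho\;dd^c\chi+\int_Y\log j_n^\ell\;dd^c\chi.\]
As $0\le\log\varrho\le\varrho$, the first integral on the right is at most
\[C\int_Y\chi_0^2\varrho\,\beta\le\frac1\pi\int_Y\chi\varrho^2\beta+C\int_{Y\cap K}\beta.\]
All these integrals are finite, so we can absorb one term and get
\[\frac1\pi\int_Y\chi\varrho^2\beta\le\int_Y\log j_n^\ell\;dd^c\chi+C\int_{Y\cap K}\beta.\]

Integrate with respect to $d^{-pn}\dif y$. By \eqref{eq:coarea}, Proposition~\ref{prop:curv}, the assumption \eqref{eq:hyp} and CLN, the right side is bounded. By \eqref{eq:density}, this says that $d^{-pn}\int\chi\,(\varrho j_n^\ell)^2\beta^m\le C$. The critical fibers meet $\{j_n^\ell>0\}$ in a null set, so \eqref{eq:r} finishes the proof.
\end{proof}

\subsection{From disks to graphs}

For small $r>0$, let $E_{n,r}$ be the set of $\lambda\in B$ such that $j_n^s(\lambda)=0$, or $r_{n,e}(\lambda)\le r$ for a set of $e$ of measure greater than $1/2$. By Lemma~\ref{lm:poincare} and Fubini's theorem,
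\begin{equation}\label{eq:E}
d^{-pn}\int_{E_{n,r}}(j_n^s)^2\beta^m\le Cr^2.
\end{equation}

\begin{lemma}\label{lm:graph}
If $r$ is small enough, independently of $n$, then each $\lambda\in B\setminus E_{n,r}$ lies on a holomorphic graph over the ball $\{|s-s(\lambda)|<r^3\}$ which is contained in $K$ and in a fiber of $V_n$.
\end{lemma}

\begin{proof}
Since $j_n^s(\lambda)>0$, the fiber of $V_n$ is near $\lambda$ the graph of a germ $\gamma$ at $s_0:=s(\lambda)$. Let $e$ be such that $r_{n,e}(\lambda)>r$. There is a disk $\varphi$ as above with $s\circ\varphi=s_0+\psi e$, where $\psi(0)=0$, $|\psi|\le2$ and $|\psi'(0)|\ge r$.

On the circle $|\zeta|=r/8$ we have $|\psi(\zeta)-\psi'(0)\zeta|\le4|\zeta|^2=r^2/16$, while $|\psi'(0)\zeta|\ge r^2/8$. By Rouch\'e's theorem, $\psi$ has an inverse branch fixing $0$ on the disk of radius $r^2/16$. The map $t\circ\varphi\circ\psi^{-1}$ extends $\zeta\mapsto\gamma(s_0+\zeta e)$ to this disk, with norm at most $1$.

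This holds for at least half of the $e$. By Lemma~\ref{lm:SW}, $\gamma$ extends to $|s-s_0|<r^3$, where $|\gamma(s)-\gamma(s_0)|\le32C_0r$. So the graph lies in $K$, and $V_n$ is constant on it by analytic continuation.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:woven}}

(i) We first choose the coordinates. Where $j_n>0$, the average of $\log(j_n/j_n^s)\ge0$ over all orthonormal coordinate systems is a finite constant depending only on $m$ and $p$. Indeed, the unitary group acts transitively on the Grassmannian, and the logarithm of the modulus of a minor is integrable on this group. The masses $\sigma_n(B)$ are bounded. By Fubini's theorem and Fatou's lemma, there are coordinates and a subsequence along which
\[\int_B\log(j_n/j_n^s)\,\dif\sigma_n\le C.\]
We fix both. Split $E_{n,r}$ according to whether $j_n^s<\sqrt r\,j_n$ or not. Using \eqref{eq:density} and \eqref{eq:E}, we get
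\begin{equation}\label{eq:defect}
\sigma_n(E_{n,r})\le\frac C{|\log r|}+Cr.
\end{equation}

(ii) For an open dyadic cube $Q\subset\C^q$, let $2Q$ be the concentric cube of twice the size. Let $\mathcal G_Q$ be the set of holomorphic maps $\gamma:2Q\to\C^p$ whose graph lies in $K$. It is compact for locally uniform convergence. The plaque $\Delta_\gamma$ is the graph of $\gamma|_Q$, and $\gamma\mapsto[\Delta_\gamma]$ is continuous.

If $b$ is a regular value of $V_n$, the set $\mathcal G_{Q}(n,b)$ of those $\gamma\in\mathcal G_Q$ whose graph lies in $V_n^{-1}(b)$ is finite, and these graphs are disjoint. The pairs $(\gamma,b)$ satisfying this inclusion form a closed set, so we can define
\[\nu_{n,Q}:=d^{-pn}\int\sum_{\gamma\in\mathcal G_Q(n,b)}\delta_\gamma\;\omega^{\otimes p}(b),\qquad S_n^k:=\sum_Q\int[\Delta_\gamma]\,\dif\nu_{n,Q}(\gamma),\]
where the last sum runs over the cubes of side $2^{-k}$.

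Since $S_n=d^{-pn}\int[V_n^{-1}(b)]\,\omega^{\otimes p}(b)$, the current $S_n-S_n^k$ is positive. Each $\Delta_\gamma$ has volume at least that of $Q$, so the mass of $\nu_{n,Q}$ is bounded independently of $n$. By Lemma~\ref{lm:graph} and \eqref{eq:defect}, applied with $r^3=\operatorname{diam}(2Q)$, the mass of $S_n-S_n^k$ on $B$ is at most $C/k$ for $k$ large. Finally, if $Q'\subset Q$ is a dyadic subcube, then $2Q'\subset2Q$. Restriction is a continuous injection $\mathrm{res}:\mathcal G_Q\to\mathcal G_{Q'}$, and $\mathrm{res}_*\nu_{n,Q}\le\nu_{n,Q'}$.

(iii) By a diagonal extraction, we may assume that $\nu_{n,Q}\to\nu_Q$ for all $Q$. Then $S_n^k$ tends to
\[S^k:=\sum_Q\int[\Delta_\gamma]\,\dif\nu_Q(\gamma).\]
The current $S-S^k$ is positive and has mass at most $C/k$ on the open set $B$. Moreover $\mathrm{res}_*\nu_Q\le\nu_{Q'}$. So $S^{k+1}-S^k$ is an integral of plaques, with respect to the positive measures $\nu_{Q'}-\mathrm{res}_*\nu_Q$. The equality $S=S^0+\sum_k(S^{k+1}-S^k)$ on $B$ gives the measure $\nu$.

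(iv) On $U\cap(Q\times\C^p)$, the current $\int[\Delta_\gamma]\,\dif\nu_Q$ and its difference with $S$ are both positive and closed. As $L$ is continuous and psh, we have there
\[0\le\int dd^c\big(L\,[\Delta_\gamma]\big)\,\dif\nu_Q(\gamma)\le dd^c(L\,S)=0.\]
Hence $L$ is pluriharmonic on $\Delta_\gamma$ for $\nu_Q$-almost every $\gamma$. The measure $\nu$ is dominated by the $\nu_Q$, so the proof is complete.\qed

\section{The plaques do not cross}\label{sec:cross}

In codimension greater than one, limits of disjoint graphs may intersect. Plaques associated with different critical points could also cross. We use the dynamics to exclude both possibilities.

We keep the assumptions of Section~\ref{sec:plaques}. We assume in addition that the critical points are marked near $\overline U$, that any two of them are either identical or everywhere distinct, and that $a_1,\dots,a_p$ are among them. By Theorem~\ref{tm:stable}, the family is stable along $\nu$-almost every plaque.

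\subsection{Expansion along a plaque}

Let $\epsilon_k(\lambda)$ be the smallest of the $p$ singular values of $\dif V_k(\lambda)$. We call a plaque $\Delta$ \emph{regular} if the family is stable along it and $\inf_\Delta\epsilon_k\to\infty$. This is a Borel condition on $\Delta$.

We call $\lambda_0\in K$ \emph{typical} if it belongs to only finitely many of the sets $B_k$ of Lemma~\ref{lm:step}. By the Borel--Cantelli lemma, $\sigma$-almost every point of $K$ is typical.

\begin{lemma}\label{lm:expand}
Let $\Delta\subset K$ be a plaque along which the family is stable, and let $\lambda_0\in\Delta$ be typical. Then $\epsilon_k\to\infty$ uniformly on a neighborhood of $\lambda_0$ in $\Delta$.
\end{lemma}

\begin{proof}
Choose $k_0$ large, so that $\lambda_0\notin B_k$ for $k\ge k_0$. Let $D_k^i(\lambda)$ be the derivative of $f_\lambda^{k-k_0}$ at $v_{k_0}^i(\lambda)$, and $|D_k^i|$ its chordal norm.

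(i) \emph{Estimates at $\lambda_0$.} The errors in Lemma~\ref{lm:step} are summable. Hence at $\lambda_0$, up to multiplicative constants independent of $k$,
\[|D_k^i|\asymp|\nabla v_k^i|\ge d^{k/4},\qquad J_k\asymp\prod_i|D_k^i|.\]
Every proper subset of $\{1,\dots,p\}$ omits some index. So \eqref{eq:split} gives $j_k^2\ge(1-pd^{-k/2})J_k^2$ at $\lambda_0$, and therefore
\begin{equation}\label{eq:wedge}
j_k(\lambda_0)\asymp\prod_i|D_k^i(\lambda_0)|.
\end{equation}

(ii) \emph{The derivatives $D_k^i$ do not vanish on $\Delta$.} By (i) and Marty's criterion, $a_i(\lambda_0)$ lies in the Julia set. Let $h_\lambda$ be the holomorphic motion of the Julia sets over $\Delta$, based at $\lambda_0$. A point of the Julia set is critical if and only if the map is not injective on any neighborhood of that point in the Julia set. So $h_\lambda$ preserves both critical and non-critical points.

It follows that $h_\lambda(a_i(\lambda_0))$ is a continuous family of critical points. Distinct critical points do not collide, so it equals $a_i(\lambda)$. Hence $v_k^i(\lambda)=h_\lambda(v_k^i(\lambda_0))$, and this point is not critical for $k\ge k_0$.

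(iii) \emph{Growth near $\lambda_0$.} Since $T_i\le T_\bif$, the function $G_\lambda(A^i)$ is pluriharmonic on $\Delta$. By (ii), \eqref{eq:sharp} and \eqref{eq:green}, we can write
\[\log|D_k^i|=u_k+O(1)\quad\text{on }\Delta,\]
with $u_k$ pluriharmonic and an error bounded independently of $k$. For $k$ large, $u_k\le C_1k$ on $\Delta$ and $u_k(\lambda_0)\ge\frac k5\log d$. Harnack's inequality, applied to $C_1k-u_k$, gives a neighborhood $W$ of $\lambda_0$ in $\Delta$ on which $|D_k^i|\ge d^{k/8}$ for all large $k$ and all $i$.

(iv) \emph{Transversality near $\lambda_0$.} For $\lambda\in W$, consider the linear maps
\[P_k^i(\lambda):=D_k^i(\lambda)^{-1}\,\dif v_k^i(\lambda):\C^m\to T_{v^i_{k_0}(\lambda)}\P^1.\]
By the chain rule, $|P_{k+1}^i-P_k^i|\le C/|D_{k+1}^i|$. By (iii), $P_k^i$ converges uniformly on $W$ to a continuous limit $P^i$. By \eqref{eq:wedge}, $P^1,\dots,P^p$ are linearly independent at $\lambda_0$. After shrinking $W$, the smallest singular value of $(P_k^1,\dots,P_k^p)$ is bounded below on $W$ for $k$ large. Hence $\epsilon_k\ge C^{-1}\min_i|D_k^i|$ on $W$, and this tends to infinity.
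\end{proof}

\subsection{Regular plaques contain all stable deformations}

\begin{lemma}\label{lm:jet}
A regular plaque satisfies property \textup{(2)} of Theorem~\ref{A}.
\end{lemma}

\begin{proof}
Let $\Delta$ be the graph of $\gamma$, and let $\varphi$ be a disk along which the family is stable, with $\lambda_0:=\varphi(0)\in\Delta$. For $\zeta$ small, put
\[\varphi_0(\zeta):=\big(s(\varphi(\zeta)),\gamma(s(\varphi(\zeta)))\big)\in\Delta.\]
Suppose that $\varphi\not\equiv\varphi_0$ near $0$. Then $\varphi-\varphi_0=\zeta^l\xi+O(\zeta^{l+1})$, with $l\ge1$ and $0\ne\xi\in\{0\}\times\C^p$. In particular $\xi\notin T_{\lambda_0}\Delta$.

The sequences $V_k\circ\varphi$ and $V_k\circ\varphi_0$ are normal near $0$, by Theorem~\ref{tm:stable}. Move $V_k(\lambda_0)$ to the origin by an isometry of each factor $\P^1$. Both maps then become holomorphic and bounded by $1$ on a disk that does not depend on $k$. The coefficient of $\zeta^l$ in their difference is $\dif V_k(\lambda_0)\xi$. By Cauchy's inequality, it is bounded in $k$.

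By normality along $\Delta$, the maps $\dif V_k(\lambda_0)$ are also bounded on $T_{\lambda_0}\Delta$. So they are uniformly bounded on the space $T_{\lambda_0}\Delta\oplus\C\xi$, which has dimension $q+1$. But for $k$ large this space meets the $p$-dimensional space $(\ker\dif V_k(\lambda_0))^\perp$ in a unit vector, whose image has norm at least $\epsilon_k(\lambda_0)$. This contradicts regularity.
\end{proof}

\subsection{The proofs of Theorem~\ref{A} and Corollary~\ref{B}}\label{sec:end}

We return to an arbitrary family. Outside a proper analytic subset $\Sigma$ of $\Lambda$, the critical points can be marked locally, in such a way that any two of them are identical or everywhere distinct. As $L$ is continuous, $T_\bif^p$ gives no mass to $\Sigma$.

Cover $\Lambda\setminus(\supp(T_\bif^{p+1})\cup\Sigma)$ by countably many coordinate balls $B^1,B^2,\dots$ with the following properties. Each is the half ball of a ball $U$ whose closure lies in this open set, and each has a boundary of zero mass for $T_\bif^p$. The disjoint open sets
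\[W^h:=B^h\setminus\bigcup_{l<h}\overline{B^l}\]
carry all the mass of $T_\bif^p$ outside $\supp(T_\bif^{p+1})$. So it is enough to represent $T_\bif^p$ on each $W^h$.

On the corresponding ball $U$, Theorem~\ref{tm:stable} shows that $T_\bif^p$ is a finite sum of currents $S=T_{a_1}\wedge\dots\wedge T_{a_p}$, where the $a_i$ are critical points. Each of them satisfies
\[0\le S\wedge T_\bif\le T_\bif^{p+1}=0.\]
Proposition~\ref{prop:woven} gives $S=\int[\Delta]\,\dif\nu(\Delta)$ on $B^h$, and the family is stable along almost every $\Delta$.

On $B^h$, the trace measure $\sigma$ is proportional to the $\nu$-integral of the volume measures of the plaques. So for $\nu$-almost every $\Delta$, almost every point of $\Delta\cap W^h$ is typical. By Lemma~\ref{lm:expand}, almost every point of $\Delta\cap W^h$ then lies in a regular subplaque contained in $W^h$. Replace $\Delta$ by its maximal subplaques of this kind, which are disjoint. This represents $S$ on $W^h$ as an integral of regular plaques. They satisfy (1) by definition and (2) by Lemma~\ref{lm:jet}.

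Summing over $S$ and $h$ gives the required representation of $T_\bif^p$. Suppose that two of its plaques $\Delta$ and $\Delta'$ meet at $\lambda$. By (1) for $\Delta'$ and (2) for $\Delta$, every germ of disk in $\Delta'$ through $\lambda$ lies in $\Delta$. So the local equations of $\Delta$ vanish on $\Delta'$ near $\lambda$. The two plaques have the same dimension, hence they coincide near $\lambda$. Thus $T_\bif^p$ is laminar, and Theorem~\ref{A} is proved.

Corollary~\ref{B} is the case $m=2$, $p=1$. Almost every parameter lies on a plaque, and uniqueness follows from (2), applied to a parametrization of each branch of a stable curve.\qed

\begin{remark}
Theorem~\ref{A} says nothing about the part of $T_\bif^p$ that may be carried by $\supp(T_\bif^{p+1})$. Theorem~\ref{D} shows that the curvature bound behind the construction does fail there. We also do not claim that the plaques have locally uniform size.
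\end{remark}

\begin{thebibliography}{dTGV}

\bibitem[BB07]{BB07} G.~Bassanelli and F.~Berteloot, \emph{Bifurcation currents in holomorphic dynamics on $\P^k$}, J. Reine Angew. Math. 608 (2007).

\bibitem[BB09]{BB09} G.~Bassanelli and F.~Berteloot, \emph{Lyapunov exponents, bifurcation currents and laminations in bifurcation loci}, Math. Ann. 345 (2009).

\bibitem[BLS]{BLS} E.~Bedford, M.~Lyubich and J.~Smillie, \emph{Polynomial diffeomorphisms of $\C^2$. IV: The measure of maximal entropy and laminar currents}, Invent. Math. 112 (1993).

\bibitem[BJX]{BJX} F.~Bianchi, Z.~Ji and J.~Xie, \emph{Equilibrium webs and stability for arbitrary families of endomorphisms of projective spaces}, arXiv:2611.06211.

\bibitem[BKM]{BKM} A.~Bonifant, J.~Kiwi and J.~Milnor, \emph{Cubic polynomial maps with periodic critical orbit, Part II: Escape regions}, Conform. Geom. Dyn. 14 (2010).

\bibitem[DeM]{DeM} L.~DeMarco, \emph{Dynamics of rational maps: Lyapunov exponents, bifurcations, and capacity}, Math. Ann. 326 (2003).

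\bibitem[dT04]{dT04} H.~De Th\'elin, \emph{Sur la laminarit\'e de certains courants}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).

\bibitem[dT08]{dT08} H.~De Th\'elin, \emph{Un crit\`ere de laminarit\'e locale en dimension quelconque}, Amer. J. Math. 130 (2008).

\bibitem[dT24]{dT24} H.~De Th\'elin, \emph{The bifurcation measure is exponentially mixing}, arXiv:2405.01939.

\bibitem[dTGV]{dTGV} H.~De Th\'elin, T.~Gauthier and G.~Vigny, \emph{Parametric Lyapunov exponents}, Bull. Lond. Math. Soc. 53 (2021).

\bibitem[Di]{Di} T.-C.~Dinh, \emph{Suites d'applications m\'eromorphes multivalu\'ees et courants laminaires}, J. Geom. Anal. 15 (2005).

\bibitem[DS]{DS} T.-C.~Dinh and N.~Sibony, \emph{Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings}, Lecture Notes in Math. 1998, Springer, 2010.

\bibitem[Du09]{Du09} R.~Dujardin, \emph{Cubic polynomials: a measurable view on parameter space}, in Complex Dynamics: Families and Friends, A K Peters, 2009.

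\bibitem[Du14]{Du14} R.~Dujardin, \emph{Bifurcation currents and equidistribution in parameter space}, in Frontiers in Complex Dynamics, Princeton Univ. Press, 2014.

\bibitem[Du16]{Du16} R.~Dujardin, \emph{A non-laminar dynamical Green current}, Math. Ann. 365 (2016).

\bibitem[DF]{DF} R.~Dujardin and C.~Favre, \emph{Distribution of rational maps with a preperiodic critical point}, Amer. J. Math. 130 (2008).

\bibitem[GOV]{GOV} T.~Gauthier, Y.~Okuyama and G.~Vigny, \emph{Hyperbolic components of rational maps: Quantitative equidistribution and counting}, Comment. Math. Helv. 94 (2019).

\bibitem[JX]{JX} Z.~Ji and J.~Xie, \emph{Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation}, arXiv:2607.12561.

\bibitem[Le]{Le} G.~Levin, \emph{Perturbations of weakly expanding critical orbits}, in Frontiers in Complex Dynamics, Princeton Univ. Press, 2014.

\bibitem[Ly]{Ly} M.~Lyubich, \emph{Some typical properties of the dynamics of rational mappings}, Uspekhi Mat. Nauk 38 (1983).

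\bibitem[MSS]{MSS} R.~Ma\~n\'e, P.~Sad and D.~Sullivan, \emph{On the dynamics of rational maps}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem[SW]{SW} N.~Sibony and P.-M.~Wong, \emph{Some results on global analytic sets}, S\'eminaire Lelong--Skoda 1978/79, Lecture Notes in Math. 822, Springer, 1980.

\end{thebibliography}

\end{document}
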